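# Arbitrarily weak layered disorder makes high-dimensional oriented percolation discontinuous

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study oriented percolation in the layered random environment of Kesten, Sidoravicius and Vares, in which each time layer is independently good or bad. For the spread-out bond model in high dimensions, we prove that every sufficiently weak, non-degenerate disorder of this kind makes the phase transition discontinuous: there is percolation at the critical point. Without disorder, the transition is continuous and mean-field. This establishes the relevance of temporal disorder predicted by the Harris–Kinzel criterion. The proof identifies the percolation region exactly, through a closed condition on the moment of order $-1/d$ of the quenched mean size of the cluster.

*MSC2020 subject classifications:* 60K35; 60K37; 82B43.

## 1. Introduction

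Let $\mathcal N=\{x\in\mathbb Z^d:0<\|x\|\le L\}$, where $\|\cdot\|$ is the supremum norm. The *layer* $n\in\mathbb Z$ consists of the oriented bonds from $(x,n-1)$ to $(y,n)$ with $y-x\in\mathcal N$. Layers are independently bad with probability $\delta$ and good otherwise. We put $p_n=p_B$ on bad layers and $p_n=p_G$ on good ones, where $0<p_B\le p_G<1$.

Given the environment $\xi=(p_n)$, the bonds of layer $n$ are open independently with probability $p_n$. We write $\mathbb P^\xi$ for this conditional law and $\mathbb P$ for the averaged law. Let $\Theta(p_G,p_B,\delta)$ be the $\mathbb P$-probability that an infinite open path starts at the origin. Let $p_c$ be the critical point of the homogeneous model.

For planar site percolation, Kesten, Sidoravicius and Vares [13] proved that a small density of bad layers does not destroy percolation. Leproult and Vares [15] proved that, when the bad layers are critical, any positive density of supercritical layers creates it. We ask whether a weak disorder also changes the nature of the transition.

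The homogeneous transition is continuous [5], with mean-field exponents when $d>4$ and $L$ is large [16]. The Harris criterion [11], adapted to temporal disorder by Kinzel [14], predicts that arbitrarily weak disorder destroys this critical behaviour. A non-rigorous renormalization analysis [19, 3] finds a flow of Kosterlitz–Thouless type, and concludes that the critical survival probability decays like $1/\log t$. We know of no published rigorous result on the critical point of the layered model. We show that in high dimensions weak disorder is relevant, and that its effect is stronger than predicted: the critical survival probability does not tend to zero.

### 1.1. Main result

**Theorem 1.1.** *There is $d_0$ such that, for $d\ge d_0$ and $L\ge L_0(d)$, there is $h_0>0$ with the following property. Let $0<h\le h_0$, $0<\delta<1$, and $p^*=\inf\{p:\Theta(p+h,p,\delta)>0\}$. Then*
$$\Theta(p^*+h,p^*,\delta)>0 .$$

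Let $M_{0,n}$ be the $\mathbb P^\xi$-expected number of sites at height $n$ reached from the origin. Consider the condition
$$\mathbb E\big[M_{0,\zeta}^{-1/d}\big]\le1\quad\text{for every bounded stopping time }\zeta\text{ of }(p_n)_{n\ge1}.\tag{H}$$

**Theorem 1.2.** *Let $d,L,h_0$ be as in Theorem 1.1, and let $0<p_G-p_B\le h_0$ and $0<\delta<1$. Then $\Theta(p_G,p_B,\delta)>0$ if and only if* (H) *holds.*

Regard a bounded stopping time as a function of the good/bad pattern. The expectation in (H) is then continuous in $(p_G,p_B,\delta)$, so (H) is a closed condition. Thus Theorem 1.2 implies Theorem 1.1. It also gives percolation at the critical point when $\delta$ is the parameter being varied.

**Remark 1.3.** By the zero–one law, $\Theta>0$ implies positive $\mathbb P^\xi$-probability of percolation for almost every $\xi$. Condition (H) holds when $p_B=p_c$, which gives an analogue of the theorem of [15]. When $p_B=p_G=p_c$, (H) holds but there is no percolation, so Theorem 1.2 is false without disorder.

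The constant $d_0$ is very large, and we have not optimized it. Our argument does not cover the planar model.

### 1.2. Sketch of the proof

The necessity of (H) is a rare-stretch argument, as in [6] (Section 2). For the converse, we group layers into blocks. These are short enough for the homogeneous mean-field bounds to apply, and long enough for the disorder to force growth (Section 3).

In Section 4 we merge bad blocks into *cores*, in the spirit of the clusters of [13]. We measure each core by its true first moment, so nothing is lost in a merger. The key estimate, (4.5), trades the rate of large cores against a negative moment of the survival probability. It shows that the rate of cores is summable over scales, with a polynomial margin.

In Section 5 we apply the second moment method [7] to a walk steered on all scales, as in [4, 10], but with the steering adapted to the cores. The second moment is a pinning partition function, which Section 6 bounds by fractional moments, as in [18, 8].

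The heuristic picture comes from the Derrida–Retaux model [9] and from the discontinuity in $1/|x-y|^2$ percolation [2].

## 2. First moments

For $a\le b$, let
$$\tau_{a,b}(x)=\mathbb P^\xi\big((0,a)\to(x,b)\big),\qquad M_{a,b}=\sum_x\tau_{a,b}(x),\qquad\theta_{a,b}=\mathbb P^\xi\big((0,a)\to\mathbb Z^d\times\{b\}\big).$$
For $I=[a,b]$ we also write $\tau_I$ and $M(I)$. A superscript $p$ refers to the homogeneous model with parameter $p$, and a superscript $c$ to $p=p_c$. By the Markov property,
$$M_{a,c}\le M_{a,b}M_{b,c},\qquad\theta_{a,c}\ge\theta_{a,b}\theta_{b,c},\qquad\theta_{a,b}\le M_{a,b}.\tag{2.1}$$
Submultiplicativity gives $M_n^c\ge1$, while $M_n^p\to0$ for $p<p_c$ by [1].

The function $\tau_I$ is invariant under permutations and reflections of the coordinates, and under reversing the order of the layers of $I$. Hence (H) implies, for all stopping times $\zeta$ and all $x>0$,
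$$\mathbb E\big[M_{0,\zeta}^{-1/d};\zeta<\infty\big]\le1,\qquad\mathbb P(\exists k:M_{0,k}\le x^{-d})=\mathbb P(\exists k:M_{-k,0}\le x^{-d})\le1/x.\tag{2.2}$$

**Proposition 2.1.** *If* (H) *fails, then $\Theta=0$.*

*Proof.* Iterating a stopping time that violates (H) cuts the environment into i.i.d. intervals $I_i$ of bounded length. The variables $X_i=-d^{-1}\ln M(I_i)$ are bounded, and $\mathbb Ee^{X_1}>1$. By Cramér's theorem, there are $0<y'<y$ such that $\mathbb P(X_1+\dots+X_j\ge jy)\ge e^{-jy'}$ for large $j$.

Fix $y''\in(y',y)$. With probability tending to one, one of the first $e^{jy''}$ disjoint groups of $j$ consecutive intervals has $M\le e^{-djy}$. At the start of that group, the cluster has at most $(Cje^{jy''})^d$ sites. Hence $\theta_{0,\infty}\le(Cj)^de^{-dj(y-y'')}$, which tends to zero. ∎

Let $\bar p$ and $\sigma^2$ be the mean and variance of $p_1$.

**Lemma 2.2.** *Suppose that $p_B,p_G\in[p_c/2,(1+p_c)/2]$. Let $f$ be a sum of quenched connection probabilities across $n$ layers, and let $q\in\mathbb R$. Then*
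$$\mathbb Ef\le f^{\bar p},\qquad\mathbb E[f^q]\le e^{C_q\sigma^2n}(f^{\bar p})^q,\qquad f^p\le(p/p_c)^nf^{c}\quad(p\ge p_c),$$
*where $C_q$ depends only on $q,d,L$.*

*Proof.* As a function of a single $p_k$, each term of $f$ is the mean of $1-(1-p_k)^A$. Here $A$ counts the bonds of layer $k$, open or not, that would complete the connection. So $f$ is increasing and concave in $p_k$, vanishes at $0$, and satisfies $|f'|+|f''|\le Cf$ on the stated range. Now replace the layers one at a time. The three bounds follow, respectively, from Jensen's inequality, Taylor's formula, and the monotonicity of $f/p_k$. ∎

For a lattice path $\pi$ across $I=[a,b]$, not necessarily open, put
$$f_\pi^-(x)=\mathbb P^\xi((x,a)\to\pi),\qquad f_\pi^+(y)=\mathbb P^\xi(\pi\to(y,b)).$$
Let $H^\pm(I)=\sup_\pi\|f_\pi^\pm\|_1$ and $J^\pm(I)=\sup_\pi\|f_\pi^\pm\|_2$, so that $1\le J^\pm\le H^\pm$. Union bounds and the finite range give
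$$H^+(I)\le\sum_{j=a}^bM_{j,b},\qquad J^+(I)\le\sum_{j=a}^b\|\tau_{j,b}\|_2,\qquad M(I),H^+(I)\le(2L(b-a)+1)^d.\tag{2.3}$$
If $I_2$ immediately follows $I_1$, then
$$H^+(I_1\cup I_2)\le H^+(I_1)M(I_2)+H^+(I_2).\tag{2.4}$$
The mirror images of these bounds hold for $H^-$ and $J^-$.

**Lemma 2.3.** *Order the paths from $(x,a)$ to $(y,b)$, and condition on $\pi$ being the first open one. Then the probability of $(x',a)\to(y',b)$ is at most*
$$\tau_I(y'-x')+f_\pi^-(x')f_\pi^+(y').$$
*It is also at most $f_\pi^+(y')$ if $x'=x$, and at most $f_\pi^-(x')$ if $y'=y$.*

*Proof.* Once $\pi$ is open, the conditioning is a decreasing event. By Harris' inequality, the configuration is dominated by an independent one with $\pi$ added. A connection in the latter either avoids the bonds of $\pi$, or contains disjoint connections to $\pi$ and from $\pi$. Apply the BK inequality. The last two bounds follow from the same domination. ∎

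## 3. Blocks

We use two published results on the homogeneous model, from [12, Theorem 1.1] and [17]. For $d>4$, $L\ge L_0(d)$, $n\ge1$ and $0\le q\le d^2$,
$$\sup_x\tau_n^c(x)\le Cn^{-d/2},\qquad\sum_x\|x\|^q\tau_n^c(x)\le Cn^{q/2}.\tag{3.1}$$

**From now on we assume (H)**, with $0<h=p_G-p_B\le h_0$ and $0<\delta<1$. We may assume $p_B\le p_c$, since otherwise percolation is immediate. By Jensen's inequality and Lemma 2.2, $M_n^{\bar p}\ge\mathbb EM_{0,n}\ge1$. Hence $\varepsilon:=\bar p-p_c\in[0,h]$.

For a large constant $K$, set
$$T=\Big\lceil\frac K{\sigma^2+\varepsilon/K}\Big\rceil,\qquad R=T^{1/2},\qquad\rho=T^{1/2+1/d},\qquad m=\lceil T^{1/d}\rceil.$$
Then $\sigma^2T\le K+1$ and $\varepsilon T\le K^2+1$. Moreover, either $\sigma^2T\ge K/2$ or $\varepsilon T\ge K^2/2$. We also fix
$$\beta=1.01,\qquad\gamma=\beta/d,\qquad\gamma_0=(1-1/d)/d,\qquad\eta=4^{-23}.$$

The constants are chosen in the order $d,L,K,h_0$. Since $T\ge K/(2h_0)$, we may always assume that $T$ is large in terms of $d,L,K$. The constants $C,c$ may depend on $d,L,K$, but **the constants implicit in exponents $O(1/d)$ and $O(1)$ are absolute**. We write $\log$ for $\log_2$.

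A *block* is an interval $B=[jT,(j+1)T]$. It is *regular* if $M(B)\ge1/T$ and $\tau_{a,b}\le T\tau_{b-a}^c$ pointwise for all $[a,b]\subseteq B$. By (2.3) and (3.1), a regular block has $H^\pm\le T^3$. Define
$$Y(B)=\begin{cases}(2^dJ^-J^+)^\gamma M^{-\gamma_0}&\text{if }B\text{ is regular},\\ T\,\big(2^d(H^-H^+)^2/M\big)^\gamma&\text{otherwise}.\end{cases}$$

**Proposition 3.1.** *For a suitable $K$ and all small $h_0$, the following hold.*

1. *A block is irregular with probability at most $T^{-100}$.*
2. *$\mathbb EY(B)\le\eta$.*
3. *For $r\ge T$, the averaged expected number of sites at height $t$ reached from $[-r,r]^d\times\{0\}$ is at most $C(r+\rho t/T)^d$.*

By Lemma 2.2 and Minkowski's inequality, for $q\ge2$ and $I\subseteq[0,T]$,
$$\mathbb E[J^\pm(I)^q]^{1/q}\le\sum_{t=0}^Te^{C_qK^2t/T}\|\tau_t^c\|_2.$$
Since $\|\tau_t^c\|_2\le Ct^{-d/4}$, this is bounded **independently of $K$** once $T$ is large. The next lemma is where the disorder is used.

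**Lemma 3.2.** *For all $x,\eta'>0$, we have $\mathbb P(M_{0,T}\le x)\le\eta'$ if $K$ is large and then $h_0$ is small.*

*Proof.* Write $M=M_{0,T}$ and fix a layer $k\in[1,T]$. Let $A_y$ count the bonds of layer $k$ whose tail is reached from the origin and whose head leads to $(y,T)$. Put $\Sigma=\sum_y\mathbb E^\xi A_y\ge M$. Apply Lemma 2.3 on both sides of a counted bond, and then Cauchy–Schwarz. This gives
$$\sum_y\mathbb E^\xi A_y^2\le\Sigma\,|\mathcal N|\,J^+([0,k-1])\,J^-([k,T]).$$
Since $\partial_{p_k}M=\sum_y\mathbb E^\xi[A_y(1-p_k)^{A_y-1}]$, Jensen's inequality yields
$$\partial_{p_k}\ln M\ge g_k:=\exp\big(-C_1J^+([0,k-1])J^-([k,T])\big),\qquad C_1=C_1(d,L).$$
The variable $g_k$ does not depend on $p_k$, and is decreasing in the environment. For any $\eta''>0$, there is $c_0>0$, independent of $K$, such that $\mathbb P(g_k<c_0)\le\eta''$.

*Case $\sigma^2T\ge K/2$.* Obtain $\xi'$ by turning each good layer in $[1,T]$ bad, independently with probability $K^{1/3}/(hT(1-\delta))$. The $\chi^2$-divergence between the laws of $\xi'$ and $\xi$ is at most $\exp(2K^{-1/3})-1$. The set $S$ of changed layers has binomial size, with mean $K^{1/3}/h$, and the event $\{k\in S\}$ is independent of $g_k$. So, with probability at least $1-5\eta''$,
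$$\ln M(\xi)-\ln M(\xi')\ge h\sum_{k\in S}g_k(\xi)\ge c_0K^{1/3}/4.$$
Therefore
$$\mathbb P(M\le x)\le\mathbb P\big(M\le xe^{-c_0K^{1/3}/4}\big)+5\eta''+o_K(1),$$
and the first term tends to zero by (2.2).

*Case $\varepsilon T\ge K^2/2$.* Obtain $\xi'$ by subtracting $\varepsilon$ from every $p_k$. Its mean is $p_c$, so Lemma 2.2 gives $\mathbb EM(\xi')^{-1}\le e^{C_{-1}(K+1)}$. With probability at least $1-2\eta''$,
$$\ln M(\xi)-\ln M(\xi')\ge\varepsilon\sum_kg_k(\xi)\ge c_0K^2/4.$$
Markov's inequality completes the proof. ∎

*Proof of Proposition 3.1.* (1) By Lemma 2.2, each inequality defining regularity fails with probability at most $CT^{-q}$, for any fixed $q$. Only polynomially many of these inequalities are non-trivial.

(2) For $0<a<1/d$, Hölder's inequality and (H) give $\mathbb EM^{-a}\le x^{-a}+\mathbb P(M\le x)^{1-ad}$. By Lemma 3.2, this can be made arbitrarily small. The regular part of $\mathbb EY$ is then small, by Hölder's inequality and the $K$-independent bounds on $J^\pm$. The irregular part is small by (1), (2.3) and Lemma 2.2.

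(3) By Lemma 2.2 it suffices to treat the homogeneous model at $\bar p$. In this model $\tau_k\le C\tau_k^c$ for $k\le T$. Cut an open path at its successive exits from translates of the box $\{\|y\|\le\rho,\ k<T\}$, and give a displacement $(y,k)$ the weight $e^{\|y\|/\rho-\omega k/T}$. By (3.1) with $q=2d$, the weighted sum of $\tau_k(y)$ over exit points is at most
$$C\big(e^{-\omega}+T^{1+d}\rho^{-2d}\big)\le\tfrac12$$
for a large constant $\omega$. The weighted sum over the box itself is at most $CT$. Hence
$$\sum_x\tau_t(x)e^{\|x\|/\rho}\le CTe^{\omega t/T}.$$
So the expected number of reached sites at distance more than $\rho(\omega t/T+\ln(CT))$ from the cube is at most $(2r+1)^d$. Counting all the nearer sites proves (3). ∎

## 4. Bad times

For an integer number $n$ of layers, put
$$\Phi(n)=\mathbb E[\theta_{0,n}^{-1/d}].$$
If $\Phi(n)<T^{1/4}$ for all $n$, then $\theta_{0,\infty}>0$ almost surely and we are done. We therefore assume the contrary. Let $s^*$ be the least integer $s\ge T^{1/4}$ with $\Phi(2^s)\le s^{1-1/d}$, and put $s^*=\infty$ if there is none.

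From now on, intervals are unions of blocks, and their endpoints, lengths and distances are counted in blocks. The subscripts of $\theta$ and $M$ still count layers.

The *size* of an interval is $\ell(I)=M(I)^{-1/d}$, and its *class* is $\lfloor\log\ell(I)\rfloor$. It is *big* if its class is at least $s^*/2$, and *small* otherwise. Put
$$\Pi(I)=\prod_{B\subseteq I}M(B)\ge M(I),\qquad\phi(\ell)=\frac\ell{T^2\log^2\ell}.$$
A *segment* is an interval of at most $m$ blocks, all regular.

**Definition 4.1.** The *cores* are the intervals generated by the following rules.

- **(P)** A segment is a core if $\Pi\le T^{-3d}$ and all its initial and final subintervals have $\Pi\le1$.
- **(E)** Let $I$ be a core and $I'$ an adjacent segment with $\Pi(I')\le T^{-2}$. Suppose that the subintervals of $I'$ containing its far end have $\Pi\le1$, and that those containing its near end have $\Pi\le T^{3d}$. Then $I\cup I'$ is a core.
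- **(M)** Let $I_1,I_2$ be non-overlapping cores, not both big, at distance at most $\phi(\min(\ell(I_1),\ell(I_2)))$. Then their convex hull is a core.

Whether an interval is a core depends only on its own layers.

**Lemma 4.2.** *Every core satisfies*
$$\ell\ge T^3,\qquad|I|\le\phi(\ell),\qquad H^\pm\le T^4\log\ell.$$
*A big core of class $s$ has at most $s2^{s^*/2}$ layers.*

*Proof.* We argue by induction. For (P), (2.4) gives $H^\pm\le mT^3$, and the other bounds are clear.

Rule (E) multiplies the size by at least $T^{2/d}\ge4$. By (2.4), it increases each of $H^\pm$ by at most $mT^3\le T^4$.

In (M), let $I_1$ precede $I_2$, let $D$ be the interval between them, and write $\ell_i=\ell(I_i)$. By (2.3), $M(D)$ and $H^\pm(D)$ are at most $(3LT\phi(\min_i\ell_i))^d$. Thus the new size is at least $4\max_i\ell_i$. By (2.4), the hull satisfies
$$H^+\le H^+(I_2)+\frac{1+H^+(I_1)}{4\log\ell_2}\le T^4\Big(\log\ell_2+\frac{\log\ell_1}{2\log\ell_2}\Big)\le T^4\big(1+\max_i\log\ell_i\big).$$
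The bound on $H^-$ is symmetric. The length bound is preserved in both (E) and (M), because $\phi(4\ell)\ge3\phi(\ell)$.

A big core is built by a sequence of at most $s$ steps, starting with the first big core. Each step adds at most $3\phi(2^{s^*/2+1})\le2^{s^*/2}/T$ blocks. ∎

Let $N_s$ be the expected number of cores of class $s$ with left end $0$, and put $y_s=2^sN_s/R$. The main result of this section is the following.

**Proposition 4.3.** *For $0\le\alpha\le1-2/d$,*
$$\sum_ss^\alpha y_s\le T^{-(1-\alpha)/4+O(1/d)}.\tag{4.1}$$
*If $s^*<\infty$, then, with $\lambda=c\,(s^*)^{-1+1/d}$,*
$$N_s\le T(s^*)^2\,2^{-s(1+3\lambda/4)}\qquad(s\ge s^*/2).\tag{4.2}$$

*Proof.* **Step 1: multiplicities.** Call a time $a$ *left-shadowed* if some interval of size $\ell\ge T^{2/d}$ ends in $[a-\ell/\log^2\ell,a]$. Define *right-shadowed* symmetrically. By (2.2), each of these events has probability at most
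$$\sum_{s\ge\lfloor(2/d)\log T\rfloor}(1+2^{s+1}s^{-2})2^{-s}\le\tfrac18.$$

Every time in a core, at distance at least $m$ from its left end, is left-shadowed. This follows by induction on the three rules. Indeed, a segment used in (E) shadows the next $m$ blocks, and a core of size $\ell$ shadows the next $\phi(\ell)+m$ blocks.

So, among pairwise intersecting cores, there are at most $m$ left ends that are not left-shadowed. The same holds for right ends. Whether $b$ is right-shadowed is independent of the layers before $b$. Therefore
$$N_s\le2m\,\mathbb P(\text{a core of class }s\text{ starts at }0).\tag{4.3}$$
By (2.2), this gives $2^sN_s\le2m$. A core of class $s$ has at most $2^s$ layers, so (4.3) also gives
$$\sum_{2^s\le n}2^sN_s\le2m\sum_s2^s\,\mathbb P(\theta_{0,n}^{-1/d}\ge2^s)\le4m\,\Phi(n).\tag{4.4}$$

**Step 2: large cores.** We claim that, whenever $\Phi(n)\ge8$,
$$\sum_{2^s\ge nT^2}2^sN_s\le\frac{Cm^2\rho}{\Phi(n)}.\tag{4.5}$$

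Let $r=Ln+T$. For $aT\ge n$, let $F_a$ be the quenched expected number of sites at height $aT$ reached from $[-r,r]^d\times\{n\}$. Call a core $I=[a,b]$ *fatal* if $aT\ge n$ and $F_aM(I)\le1$. Let $\zeta$ be the first height at which a fatal core ends.

This is a stopping time, it is independent of the first $n$ layers, and $M_{0,\zeta}\le\theta_{0,n}$ when $\zeta<\infty$. Hence (2.2) gives
$$\Phi(n)\,\mathbb P(\zeta<\infty)\le1.\tag{4.6}$$

Suppose that $2^s\ge nT^2$ and $n/T\le a\le c2^s/\rho$. By Proposition 3.1(3), $\mathbb P(F_a>2^{sd})\le1/8$ if $c$ is small. Count the cores $[a,b]$ of class $s$, over all such $s$ and $a$, for which:

- $F_a\le2^{sd}$, $\zeta>aT$, and $a$ is not left-shadowed;
- $b$ is not right-shadowed.

The first condition depends only on the layers before $a$, and has probability at least $5/8$. The second depends only on the layers after $b$, and has probability at least $7/8$. The expected count is thus at least $c\sum_{2^s\ge nT^2}2^sN_s/\rho$.

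Every counted core is fatal and contains the height $\zeta$. By Step 1, the count is at most $m^2\mathbf 1\{\zeta<\infty\}$. Together with (4.6), this proves (4.5).

**Step 3: big cores.** Suppose that $s^*<\infty$. Put $n=2^{s^*}$, $\bar\Phi=(s^*)^{1-1/d}$, and
$$G(x)=x\,\mathbb P(\theta_{0,n}^{-1/d}\ge x).$$
Then $G\le\bar\Phi$ and $\int_1^\infty G(x)\,dx/x\le\bar\Phi$.

Each layer multiplies $\theta_{0,k}^{-1/d}$ by at most $C_0=(p_c/2)^{-1/d}$. Stopping when this quantity first reaches $x$, and using (2.1), we get
$$G(C_0xy)\le C_0G(x)G(y)\qquad(x,y\ge1).$$
The integral bound provides $x_0\in[1,e^{C\bar\Phi}]$ with $C_0G(x_0)\le1/e$. Iterating gives $G(x)\le e\bar\Phi x^{-2\lambda}$ with $\lambda=c/\bar\Phi$. Hence
$$\mathbb E\big[\theta_{0,n}^{-(1+\lambda)/d}\big]\le C(s^*)^2.$$

By Lemma 4.2, a big core of class $s$ fits in $j=\lceil s2^{-s^*/2}\rceil$ windows of $n$ layers. By (4.3), (2.1) and independence,
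$$N_s\le2m\,2^{-s(1+\lambda)}\big(C(s^*)^2\big)^j,$$
which implies (4.2).

**Step 4: summation.** Take the first $n$ with $\Phi(n)\ge T^{1/4}$, so that $\Phi(n)\le C_0T^{1/4}$. Use (4.4) and (4.5), and bound the $O(\log T)$ remaining classes by $2^sN_s\le2m$. We obtain
$$\sum_sy_s\le T^{-1/4+O(1/d)}.$$
For $T^{1/4}\le s<s^*$, (4.5) with $n=2^s$ gives
$$\sum_{s'\ge2s}y_{s'}\le T^{O(1/d)}s^{-1+1/d}.$$
Summing over dyadic ranges proves (4.1) for the small classes. The big classes are negligible by (4.2), because $\lambda s^*=c(s^*)^{1/d}$ and $s^*\ge T^{1/4}$. ∎

## 5. Crossing bad times

Fix a horizon of $n$ blocks. Let $\mathcal F$ be a family of non-overlapping cores in $[0,n]$ that covers as many blocks as possible and, subject to this, has the fewest members. The members of $\mathcal F$ and the uncovered blocks are the *pieces*. We have:

- **(F1)** every uncovered segment has $\Pi>T^{-3d}$;
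- **(F2)** every uncovered segment adjacent to a member of $\mathcal F$ has $\Pi>T^{-2}$;
- **(F3)** two members, not both big, are at distance more than $\phi$ of the smaller of their sizes.

Indeed, a shortest segment violating (F1) satisfies (P). A shortest segment violating (F2) satisfies (E), where the bound $T^{3d}$ follows from (F1). A pair violating (F3) could be merged by (M).

### 5.1. A steered walk

For $u\ge0$, write $\bar u=u+\log T$. A dyadic interval $Q$ of $2^u$ blocks has *scale* $u$. It is *active* if some core of size at least $R2^u\bar u^{-5/4}$ lies entirely within distance $\bar u^{1/10}2^u$ of $Q$. An active $Q$ places a *demand* $\bar u^{-1/2}$ on each of its blocks. By (4.1), the expected total demand on a block is at most
$$C\sum_sN_s\sum_{u:\,2^u\le C2^ss^{5/4}/R}\bar u^{-2/5}2^u\le C\sum_ss^{17/20}y_s=o(1).\tag{5.1}$$

Let $v_u=c(u+1)^{-1-1/d}$, normalized so that $\sum_uv_u=1/2$. For a block $B\subseteq Q$, the *share* of $Q$ in $B$ is $v_u$, plus the demand of $Q$ if the total demand on $B$ from scales at most $u$ does not exceed $1/2$. The shares in a block sum to at most one.

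Given $\xi$, we define a walk from $0$ that takes one step across each piece $I$. Put $r=T^{1/2-3/d}$.

1. Each dyadic interval $Q$ receives an independent uniform variable $U_Q\in[0,1]^d$.
2. Each uncovered block independently chooses at most one $Q$, with probabilities equal to the shares.
3. The absolute values of the coordinates of the step are drawn from $\mu_I=\tau_I/M(I)$.
4. If the piece has chosen $Q$ and coordinate $i$ has absolute value greater than $r$, its sign is $+$ with probability $U_{Q,i}$. All other signs are fair.

Given the variables $U$, the steps are independent. By reflection symmetry, their laws are bounded pointwise by $2^d\mu_I$.

For a union $D$ of consecutive pieces, let $\kappa(D)$ be the largest conditional probability of any given displacement across $D$. Here we condition on $(U_Q)_{Q\not\subseteq D}$ and take the supremum over its values. Put $\kappa(\emptyset)=1$. The function $\kappa$ is decreasing under inclusion, and $\kappa(D)\ge(3LT|D|)^{-d}$ for $D\ne\emptyset$.

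### 5.2. The second moment

Let $S$ be a set of pieces. A *stretch* of $S$ is a maximal run of consecutive uncovered blocks belonging to $S$. A *gap* is a maximal interval of pieces outside $S$ that is followed by a piece of $S$. A gap $D$ is *obstructed* if it contains a member of $\mathcal F$ of size at least $T^{3/2}|D|$.

Give a core $I$ and a stretch $P=(B_1,\dots,B_k)$ the weights
$$w(I)=\frac{2^{d+1}H^-(I)H^+(I)}{M(I)},\qquad w(P)=H^-(B_1)H^+(B_k)\prod_{j=1}^k\frac{2^dJ^-(B_j)J^+(B_j)}{M(B_j)}.$$
Summing over the sets $S$ with no obstructed gap, define
$$Z_n=\sum_S\ \prod_{\text{cores}}w\prod_{\text{stretches}}w\prod_{\text{gaps}}\kappa.$$

**Proposition 5.1.** $\theta_{0,nT}\ge1/Z_n$.

*Proof.* Let $(x_j)$ be the walk, with expectation $\mathbf E$, and let $I_j$ be the pieces. Put
$$W=\mathbf E\prod_j\frac{\mathbf 1\{x_{j-1}\to x_j\text{ across }I_j\}}{\tau_{I_j}(x_j-x_{j-1})}.$$
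Then $\mathbb E^\xi W=1$, so $\theta_{0,nT}\ge1/\mathbb E^\xi W^2$. By Lemma 2.3, $\mathbb E^\xi W^2$ is at most an average, over paths $\pi_j$, of
$$\mathbf E\prod_j\Big(1+\frac{f_{\pi_j}^-(x_{j-1})f_{\pi_j}^+(x_j)}{\tau_{I_j}(x_j-x_{j-1})}\Big).$$

Expand the product over sets $S$, and condition on those $U_Q$ for which $Q$ lies in no gap. For a piece in $S$, the step law divided by $\tau_{I_j}$ is at most $2^d/M(I_j)$. The displacements across distinct gaps are conditionally independent. We can now sum over the positions:

- between two adjacent blocks of $S$, Cauchy–Schwarz gives the factor $J^+J^-$;
- between any other consecutive pieces of $S$, separated by $D$, we get $H^+\kappa(D)H^-$;
- the two ends contribute $\kappa H^-$ and $H^+$.

Thus $\mathbb E^\xi W^2$ is bounded by the sum defining $Z_n$, taken over all $S$ and with the weight of each core halved.

Suppose that $I$ obstructs a gap $D$, splitting it into $D_1$ and $D_2$. Since $w(I)/2\ge\ell(I)^d\ge1/\kappa(D_2)$, we have
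$$\kappa(D)\le\kappa(D_1)\,\tfrac12w(I)\,\kappa(D_2).$$
So adding $I$ to $S$ does not decrease its term. Repeat until no gap is obstructed. A resulting set with $j$ cores has at most $2^j$ preimages, which restores the full weights. ∎

By Lemma 4.2, a core of class $s$ satisfies
$$w(I)^\gamma\le(Ts)^{O(1/d)}2^{s\beta}.\tag{5.2}$$
We next bound the other factors by variables that depend only on the layers concerned.

**Lemma 5.2.** *A stretch $P$ of $k$ blocks satisfies*
$$w(P)^\gamma\le T^{0.03+O(1/d)}\,2^k\prod_{B\subseteq P}Y(B).$$
*The factor $T^{0.03}$ can be omitted if $P$ is adjacent to a member of $\mathcal F$.*

*Proof.* Remove the irregular blocks, and cut the rest into segments, starting from the adjacent member if there is one. Apart from a segment at the starting end, there are at most $k/m$ segments, plus one for each irregular block.

By (F1), each segment satisfies
$$\Pi^{-\gamma}\le T^{0.03+3/d}\,\Pi^{-\gamma_0}\le T\,\Pi^{-\gamma_0}.$$
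The factors $T$ are absorbed by $T^{k/m}\le2^k$ and by the definition of $Y$ on irregular blocks. For a segment adjacent to a member of $\mathcal F$, (F2) improves the loss to $T^{O(1/d)}$. Finally, the end factors $H^\pm$ are at most $T^3$ on regular blocks, and are included in $Y$ on irregular ones. ∎

For an interval $D$ of $t\ge1$ blocks, fix a dyadic interval $Q(D)\subseteq D$, of scale $u$, with $2^u\ge t/8$. If $t>8$, choose it so that its two dyadic neighbours also lie in $D$.

**Lemma 5.3.** *There is an event $\mathcal G(D)$, determined by the layers of $D$, of probability at least $1-(Tt)^{-10}$, with the following property. If $D$ is an unobstructed gap and $\mathcal G(D)$ occurs, then*
$$\kappa(D)\le T^7(Rtv)^{-d},$$
*where $v=\bar u^{-1/2}$ if $Q(D)$ is active and $v=v_u$ otherwise.*

*Proof.* Call a block of $Q=Q(D)$ *free* if:

- it is regular;
- it lies in no core of size less than $T^{3/2}t$;
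- its total demand from scales at most $u-3\log\bar u$ is at most $1/4$.

Let $\mathcal G(D)$ be the event that at least half the blocks of $Q$ are free.

By Proposition 3.1, (4.1) and (5.1), a block fails to be free with probability $o(1)$. By Lemma 4.2, being free depends only on the blocks within distance $2^u/\bar u^2$. If $2^u\ge\bar u^2$, Hoeffding's inequality for finitely dependent variables gives
$$\mathbb P(\mathcal G(D)^c)\le e^{-c\bar u^2}\le(Tt)^{-10}.$$
If $2^u<\bar u^2$, the last two requirements are vacuous, and a union bound suffices.

The remaining scales up to $u$ place a total demand of at most $(3\log\bar u+1)(\bar u/2)^{-1/2}\le1/4$ on a block. So, in an unobstructed gap, each free block is uncovered and gives $Q$ a share of at least $v$.

For a regular block $B$, (3.1) with $q=d^2$ gives
$$\mu_B(x)\le CT^{2-d/2}(1+\|x\|/\rho)^{-2d}.$$
This has two consequences. First, $\mu_B(\|x\|\le r)\le1/2$. By symmetry, each coordinate therefore exceeds $r$ in absolute value with probability at least $1/(2d)$. Second, if we partition $\mathbb Z^d$ into cubes of side $\lceil r\rceil$, then
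$$\sum_{\text{cubes}}\ \max_{\text{cube}}\mu_B\le CT^{6-d/2}.$$
Set one free block aside and bound its step law by $2^d\mu_B$. It remains to show that the rest of the displacement falls in any given cube of side $\lceil r\rceil$ with probability at most $C(tv)^{-d}$.

Condition on everything except $U_Q$ and the signs it governs. Suppose that it governs $A_i$ signs in coordinate $i$. Independently in each coordinate, the number of plus signs is uniform on $\{0,\dots,A_i\}$. They may be placed at the start of an independent uniformly random ordering. Given that ordering, the possible sums are more than $2r$ apart. The conditional probability is thus at most $\prod_i(1+A_i)^{-1}$.

Each $A_i$ is a sum of independent Bernoulli variables, and $1+\mathbf EA_i\ge ctv$. Hölder's inequality and Chernoff's bound give $\mathbf E\prod_i(1+A_i)^{-1}\le C(tv)^{-d}$, as required. ∎

## 6. Percolation

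Let $\mathcal E$ be the event that every core in $[0,\infty)$, of size $\ell$, starts after time $\phi(\ell)$. By (4.1), $\mathbb P(\mathcal E)\ge3/4$. Put $\gamma^*=\gamma$ if $s^*=\infty$, and $\gamma^*=(1+\lambda/4)/d<\gamma$ otherwise.

**Proposition 6.1.** $\sup_n\mathbb E[Z_n^{\gamma^*};\mathcal E]<\infty$.

We work on $\mathcal E$, and sum in three stages.

### 6.1. Links

The *items* of $S$ are its cores, together with those stretches that touch neither a core of $S$ nor time $0$. The big cores of $S$ and time $0$ are the *anchors*. The remaining items are *small items*.

A *link* is the interval between two consecutive items, or between time $0$ and the first item. Its content is of one of two kinds:

- a gap, with a possibly empty stretch at each end;
- *glued*, meaning entirely contained in $S$.

A glued link joins two cores, or time $0$ and a core. Unless it joins two big cores, its length exceeds $\phi(T^3)$, by (F3) and the definition of $\mathcal E$.

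For a link $D$ of length $t$, put $\bar t=\log(Tt)$. A core *helps* $D$ if it has size at least $2Rt\,\bar t^{-5/4}$ and lies entirely within distance $t\,\bar t^{1/10}/40$ of $D$.

**Lemma 6.2.** *The sum, over the contents of a link $D$, of the $\gamma$-th powers of their weights is at most $X(D)$. If $D$ is helped, it is at most $X^+(D)$. These variables depend only on the layers of $D$, and*
$$\mathbb EX(D)\le T^{O(1/d)}(Rt)^{-\beta}\,\bar t^{\,\beta(1+1/d)},\qquad\mathbb EX^+(D)\le T^{O(1/d)}(Rt)^{-\beta}\,\bar t^{\,\beta/2}.$$
*There are two exceptions. The link starting at $0$ carries an extra factor $T$. For a link between two big cores, of any length $t\ge0$, we have only*
$$\mathbb EX(D)\le T(1+t)^{-\beta}\log^2(T(1+t)).$$

*Proof.* Bound the stretches by Lemma 5.2. Bound the $\gamma$-th power of the weight of a gap $D'$ of length $t'$ by
$$T^{7\gamma}(Rt'v)^{-\beta}+\mathbf 1_{\mathcal G(D')^c}.$$
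These bounds involve disjoint sets of layers. A stretch of $k$ blocks adjacent to a core contributes at most $T^{O(1/d)}(2\eta)^k$ in expectation. The stretch starting at $0$ costs an extra factor of at most $T$.

If $t'\ge t/2$, use $v=v_u$ in general. When $D$ is helped, $Q(D')$ is active, and we use $v=\bar u^{-1/2}$ instead. These contents give the stated bounds.

The contents with $t'<t/2$ contribute at most $T^{O(1/d)}R^{-\beta}2^{-t}$. The glued content contributes at most $T^{O(1/d)}(2\eta)^t$, which is less than $(Rt)^{-\beta}$ when $t>\phi(T^3)$. ∎

### 6.2. Small items

Let $D$ be the interval between two consecutive anchors. Consider all arrangements of small items in $D$ that are *separated*: each core of class $s$ is at distance more than $\phi(2^s)$ from the anchors, and from every other core of class at least $s$. On $\mathcal E$, the arrangements that occur in $Z_n$ are separated, by (F3).

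Let $V(D)$ be the sum, over separated arrangements, of the product of the following factors:

- for a core, the bound (5.2), times the indicator that the interval is a core of that class;
- for a stretch, the bound of Lemma 5.2;
- for a link, $X^+$ if it is helped by a core of the arrangement, and $X$ otherwise.

Define $V_\infty$ in the same way for the half-line following the last anchor. It includes a possible terminal stretch, attached to the last item or anchor. By Lemma 5.2, the sum over this stretch has expectation at most $T$.

**Lemma 6.3.** *We have $\mathbb EV_\infty\le T^3$ and, for $|D|=t$,*
$$\mathbb EV(D)\le T^3(1+t)^{-\beta}\log^2(T(1+t)).$$

*Proof.* The factors in each term involve disjoint sets of layers, and so are independent. We match the items with distinct links, as follows.

Remove the items one at a time: first the stretches, and then the cores in increasing order of class, breaking ties by position. Each removal joins two intervals. Every current interval $D'$ carries a representative link $D''\subseteq D'$ and a counter $\nu$, such that
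$$|D'|\le4^\nu|D''|.$$
Initially the intervals are the links, and $\nu=0$. For $V_\infty$, the last interval is infinite.

Give a stretch of $k$ blocks the *index* $k$, and give a core the index $k=1$. When an item is removed, assign to it the representative and the counter of the shorter adjacent interval. The joined interval inherits the representative of the longer one, and its counter increases by $k$.

This preserves the displayed inequality. For a stretch, we use $2+k\le4^k$. For a core of class $s$, both adjacent intervals are longer than $\phi(2^s)$, whereas the core has length at most $2\phi(2^s)$.

The matching has three properties.

1. The assigned counters and the final counter have sum at most the sum of the indices.
2. A core of class $s$, assigned a link of length $t$ and a counter $\nu$, has $t\ge4^{-\nu}\phi(2^s)$. It lies within distance $3\cdot4^\nu t$ of that link.
3. Given the types and classes of the $j$ items, the matching is determined by $j$ binary choices.

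Fix these choices, and sum freely over the length of each assigned link.

*A stretch of $k$ blocks*, together with its link, contributes at most
$$T^{0.03+O(1/d)}R^{-\beta}(2\eta)^k.$$

*For a core of class $s$*, summing over its length gives the factor $N_s$. Put $t_1=2^ss^{5/4}/(8R)$.

If $t\le t_1$, the core is large enough to help its link. This is immediate if $\bar t\ge s/2$, and otherwise $2Rt\le2^{s/2}$. By property 2, either the core does help, or $\bar t^{\,2}\le C4^{20\nu}$. In both cases the link has expectation at most $4^{20\nu}T^{O(1/d)}(Rt)^{-\beta}s^{\beta/2}$. Summing over $t\ge4^{-\nu}\phi(2^s)$ and using (5.2), we obtain the contribution
$$4^{21\nu}(Ts)^{O(1/d)}\,y_s\,(T^{3/2}s^2)^{0.01}\,s^{\beta/2}.$$

The lengths $t>t_1$ contribute at most
$$(Ts)^{O(1/d)}\,y_s\,s^{\beta-\frac54(0.01)}=(Ts)^{O(1/d)}\,y_s\,s^{1-1/400}.$$

By property 1, we may replace the powers of $4^\nu$ by a factor $4^{21k}$ for each item. We now use (4.1) and the choice $\eta=4^{-23}$. Including the binary choice, the total contribution of one item is at most
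$$T^{O(1/d)}\Big(T^{0.03-\beta/2}+T^{0.015-0.118}+T^{-1/1600}\Big).$$
**We choose $d_0$ so that, for $d\ge d_0$, this is a negative power of $T$** and all the exponents $\alpha$ used above are at most $1-2/d$. The sum over the number of items is then a geometric series with ratio at most $1/2$. This proves the bound on $V_\infty$.

For $V(D)$, one link remains unassigned. Its length is determined by the other lengths, and is at least $4^{-\nu}t$, where $\nu$ is the final counter. Lemma 6.2 then supplies the factor $(1+t)^{-\beta}\log^2(T(1+t))$. Its cost $4^{\beta\nu}$ is again covered by property 1. ∎

### 6.3. Big cores

*Proof of Proposition 6.1.* If $s^*=\infty$, there are no big cores. Subadditivity of $x\mapsto x^\gamma$ gives $Z_n^\gamma\le V_\infty$ on $\mathcal E$, and Lemma 6.3 applies.

Otherwise, group the terms of $Z_n$ according to their big cores $I_1,\dots,I_j$. Let $D_i$ be the interval between $I_i$ and the preceding anchor. The sum over the contents of $D_i$ is at most $V(D_i)^{1/\gamma}$. Hence, on $\mathcal E$,
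$$Z_n^{\gamma^*}\le\sum_{j\ge0}\ \sum_{I_1,\dots,I_j}V_\infty^{\gamma^*/\gamma}\prod_{i=1}^jV(D_i)^{\gamma^*/\gamma}\,w(I_i)^{\gamma^*}.$$
The factors depend on disjoint sets of layers. By Jensen's inequality and Lemma 6.3,
$$\sum_{t\ge0}\mathbb E\big[V([0,t])^{\gamma^*/\gamma}\big]\le T^3\sum_{t\ge0}(1+t)^{-1-\lambda/4}\log^2(T(1+t))\le T^4\lambda^{-3}.$$
By Lemma 4.2 and (4.2), the expected sum of $w^{\gamma^*}$ over the big cores with a given left end is at most
$$T\sum_{s\ge s^*/2}s\,N_s\,2^{s(1+\lambda/4)}\le(Ts^*)^{O(1)}\,2^{-\lambda s^*/4}.$$
Since $\lambda s^*=c(s^*)^{1/d}$ and $T\le(s^*)^4$, the product of these two bounds is at most $1/2$. Summing over $j$ proves the proposition. ∎

*Proof of Theorem 1.2.* Necessity is Proposition 2.1. Assume (H). By Proposition 6.1 and Markov's inequality, there is $x<\infty$ such that $\mathbb P(Z_n\le x)\ge1/2$ for every $n$. By Proposition 5.1, $\mathbb P(\theta_{0,nT}\ge1/x)\ge1/2$. These events decrease with $n$, so
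$$\Theta(p_G,p_B,\delta)=\mathbb E\,\theta_{0,\infty}\ge\frac1{2x}>0.\qquad∎$$
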